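\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rr}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Condensation or exponential instability]{Steady states of the Keller-Segel system in higher dimensions: condensation on hypersurfaces or exponential instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary solutions of the Neumann problem
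$$-\Delta u+u=\lambda e^u\ \text{ in }\Om,\qquad \partial_\nu u=0\ \text{ on }\partial\Om,$$
as $\lambda\to0$, where $\Om$ is any smooth bounded domain of $\rr^N$, $N\ge3$. These are the steady states of the Keller-Segel system. If the mass stays away from zero, then along a subsequence either the Morse index exceeds a negative power of $\lambda$, or the mass is comparable to $|\ln\lambda|$ and $u/|\ln\lambda|$ converges strongly in $H^1$ to a Lipschitz function. Unless this function is constant, it solves a free boundary problem, and the mass condenses on a hypersurface whose interior singularities have dimension at most $N-2$. No symmetry and no energy bound are assumed.
\end{abstract}

\maketitle

\section{Introduction}

In chemotaxis, cells drift up the gradient of a chemical which they themselves produce. The standard model, due to Keller and Segel \cite{ks}, couples the cell density $v$ and the concentration $u$ of the chemical through
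\begin{equation}\label{ks}
\begin{cases}
v_t=\Delta v-\Div(v\nabla u)&\text{in }\Om,\\
u_t=\Delta u-u+v&\text{in }\Om,\\
\partial_\nu u=\partial_\nu v=0&\text{on }\partial\Om,
\end{cases}
\end{equation}
where $\Om\subset\rr^N$ is a smooth bounded domain with outer normal $\nu$. At a positive steady state $v=\lambda e^u$ for a constant $\lambda>0$, so that
\begin{equation}\label{p}
-\Delta u+u=\lambda e^u\ \text{ in }\Om,\qquad \partial_\nu u=0\ \text{ on }\partial\Om.
\end{equation}
All solutions below are classical. We are interested in the limit $\lambda\to0$, and we write
$$L=|\ln\lambda|,\qquad v=\lambda e^u=e^{u-L},\qquad M=\int_\Om v=\int_\Om u .$$

The study of \eqref{p} goes back to Schaaf \cite{s} for $N=1$ and to Biler \cite{b} for radial solutions. In the plane, solutions with bounded mass $M$ can concentrate only at finitely many points (Senba and Suzuki \cite{ss}, Wang and Wei \cite{ww}), and del Pino and Wei \cite{dw} built solutions with any number of such points.

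Pistoia and Vaira \cite{pv} found a different phenomenon. In a ball of any dimension $N\ge2$ there are radial solutions whose mass has order $L$ and condenses on the whole boundary. For them $u/L$ converges to the solution of
\begin{equation}\label{G}
-\Delta\mathcal U+\mathcal U=0\ \text{ in }\Om,\qquad \mathcal U=1\ \text{ on }\partial\Om.
\end{equation}
Del Pino, Pistoia and Vaira \cite{dpv} obtained such solutions in all planar domains, along a sequence of values of $\lambda$. Bonheure, Casteras and Noris \cite{bcn1,bcn2} found radial solutions with interior layers. Agudelo and Pistoia \cite{ap} found solutions with bounded mass which concentrate in codimension two, in domains with rotational symmetry. For related planar equations, Kowalczyk, Pistoia, Rybka and Vaira \cite{kprv} derived formally the free boundary problems that a curve of concentration should satisfy.

These constructions leave open the converse question. Which shapes can a steady state of large mass take, and why should hypersurfaces and the scale $|\ln\lambda|$ appear? For $N\ge3$ the problem is supercritical, and the blow-up analysis known to us requires bounds on the mass and on the Dirichlet energy (see \cite{fwww} and its references). Both bounds fail for the solutions of \cite{pv}.

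In this paper we answer the question for all steady states that are not exponentially unstable. The Morse index $\ind(u)$ is the number of negative Neumann eigenvalues of $-\Delta+1-v$. Imposing the mass constraint of \eqref{ks} changes it by at most one.

Let $u_n$ solve \eqref{p} with
\begin{equation}\label{hyp}
N\ge3,\qquad \lambda_n\to0,\qquad \inf_nM_n>0 .
\end{equation}
It is elementary (Lemma \ref{basic}) that, along a subsequence which we fix from now on,
\begin{equation}\label{lim}
\frac{u_n}{L_n}\to U\ \text{ in }L^1(\Om),\qquad \frac{M_n}{L_n}\to\ell,\qquad \frac{v_n}{M_n}\rightharpoonup P,\qquad \frac{v_n}{L_n}\rightharpoonup\mu=\ell P .
\end{equation}
Here $P$ is a probability measure on $\overline\Om$, the function $U$ is the Neumann potential of $\mu$, and $0\le U\le1$. We may also assume that the normalized entropy has a limit,
$$\cE:=\lim_{n\to\infty}\frac1{M_nL_n}\int_\Om v_n\ln v_n\in[0,+\infty].$$
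The main result is the following alternative.

\begin{theorem}\label{main}
Let $\Om$ be any smooth bounded domain and assume \eqref{hyp}.

\smallskip\noindent
{\rm(A)} If $\cE>0$, there is $\kappa>0$ such that $\ind(u_n)\ge\lambda_n^{-\kappa}$ and $\max v_n\ge\lambda_n^{-\kappa}$ for large $n$. Moreover, either $U\equiv0$ or $u_n/L_n$ does not converge strongly in $H^1(\Om)$.

\smallskip\noindent
{\rm(B)} If $\cE=0$, then $\ell_0\le\ell\le|\Om|$ for a constant $\ell_0=\ell_0(\Om)>0$, and $u_n/L_n\to U$ strongly in $H^1(\Om)$. The function $U$ is Lipschitz, with a constant depending only on $\Om$, and
$$\supp\mu=\Gamma:=\{x\in\overline\Om:U(x)=1\}.$$
In particular $-\Delta U+U=0$ in $\Om\setminus\Gamma$ and $\partial_\nu U=0$ on $\partial\Om\setminus\Gamma$. Either $U\equiv1$, or $\Gamma$ is a disjoint union $\cR\cup\cS$ with the following properties, for every $\alpha<1$.
\begin{itemize}
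\item[(i)] Near a point of $\cR\cap\Om$, the set $\Gamma$ is a $C^{1,\alpha}$ hypersurface, $U$ is $C^{1,\alpha}$ up to $\Gamma$ from each side, and the two one-sided values of $|\nabla U|$ are equal and positive.
\item[(ii)] Near a point of $\cR\cap\partial\Om$, the set $\Gamma$ either coincides with $\partial\Om$ or is a $C^{1,\alpha}$ hypersurface meeting $\partial\Om$ orthogonally.
\item[(iii)] The set $\cS$ is closed, $\cS\cap\Om$ has Hausdorff dimension at most $N-2$, and
\begin{equation}\label{mu}
\mu=2|\nabla U|\,\mathcal H^{N-1}|_{\cR\cap\Om}+|\nabla U|\,\mathcal H^{N-1}|_{\cR\cap\partial\Om}.
\end{equation}
\end{itemize}
\end{theorem}

Thus the conclusions of (B) hold whenever $\ind(u_n)$ or $\max v_n$ is at most $e^{o(L_n)}$. All cases occur. The larger constant solution gives $U\equiv1$. The solutions of \cite{pv} have $\max v=O(L^2)$ and give a hypersurface. Every sequence with $M_n=o(L_n)$, such as those of \cite{ap}, falls under (A). The theorem also yields a converse of \cite{pv} in every domain.

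\begin{corollary}\label{bordo}
Assume \eqref{hyp}, $\cE=0$ and $P(\Om)=0$. Then $\Gamma$ is a nonempty union of connected components of $\partial\Om$. If $\partial\Om$ is connected, then $u_n/L_n\to\mathcal U$ in $H^1(\Om)$ and $v_n/L_n\rightharpoonup\partial_\nu\mathcal U\,\mathcal H^{N-1}|_{\partial\Om}$, where $\mathcal U$ solves \eqref{G}.
\end{corollary}

The central step is an inequality which holds for every sequence of solutions. It says that mass lying where $U<1$ must have exponentially large density.

\begin{theorem}\label{entropy}
There is $c_N>0$, depending only on $N$, such that \eqref{hyp} implies
$$\cE\ge c_N\int_{\overline\Om}(1-U)\,dP .$$
\end{theorem}

The difficulty is the following. The mass could gather in thin bundles around sets of codimension two, with very large mass per unit $(N-2)$-volume. Across such a bundle $u$ could rise by a multiple of $L$ while $v$ stays moderate. The bundles would carry energy which is lost in the limit, and nothing is known beforehand about their shape.

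We show that they must split at a definite rate. To do so we write the attraction between cells as the divergence of a positive semidefinite tensor, by the formula of Irving and Kirkwood \cite{ik}. We then apply Serre's compensated integrability \cite{se1}. Serre combined these two tools for Vlasov equations in \cite{se2}. What we add is a lower bound for the determinant of the mollified tensor, valid for every density, and an iteration over scales with summable losses. The outcome, Proposition \ref{key}, plays the role that $\eta$-ellipticity \cite{bbo} plays for the Ginzburg-Landau equation.

There is a close analogy between the limit problem and the segregated configurations of Tavares and Terracini \cite{tt}, and also with stationary multi-valued harmonic functions \cite{two,multi}. In our case $1-U$ solves an equation whose source does not vanish on the free boundary, as in the sublinear problems of Soave and Weth \cite{sw} and Soave and Terracini \cite{st}. Our treatment of $\Gamma$ adapts the methods of \cite{tt,sw,st}. We do not construct new solutions, we do not classify the limits in case (A), and we do not estimate the dimension of $\cS\cap\partial\Om$.

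Section \ref{sec2} introduces the rescaled problem and states Proposition \ref{key}, which is proved in Section \ref{sec3}. Theorem \ref{entropy} is deduced in Section \ref{sec4}. Section \ref{sec5} treats the free boundary, and Section \ref{sec6} completes the proofs.

\section{The rescaled problem}\label{sec2}

Glue two copies of $\overline\Om$ along $\partial\Om$, using Fermi coordinates near $\partial\Om$. This gives a closed manifold, the \emph{double} of $\Om$, with a Lipschitz metric $g$. We extend all functions evenly. A solution of \eqref{p} becomes a $C^2$ solution of $-\Delta_gu+u=v$. In coordinates
$$\Delta_g=\gamma^{-1}\Div(A\nabla\,\cdot\,),\qquad \gamma=\sqrt{\det g},\qquad A=\gamma g^{-1}.$$
By \emph{coordinates at $x$ of size $r$} we mean a chart of a fixed finite atlas composed with an affine map, such that $x$ is the origin and $r^{-2}g$ is the identity there. We call the rescaled metric $g$ again. There is $r_0=r_0(\Om)\le1$ such that for $r\le r_0$
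\begin{equation}\label{metric}
g(0)=I,\qquad \operatorname{Lip}(g;B_8)\le1/(100N).
\end{equation}
In this section and the next, $C$ and $c$ are positive constants depending only on $N$.

We use the Rellich identity for Lipschitz coefficients (compare \cite{gl}). Put $\varpi=Ay\cdot y/|y|^2$ and $\beta=Ay/\varpi$. Then $\beta$ is Lipschitz, $\beta\cdot y=|y|^2$ and $\nabla\beta=I+O(|y|)$. Let $D(s)=s^{2-N}\int_{B_s}A\nabla\psi\cdot\nabla\psi$. Integrating the divergence of $(A\nabla\psi\cdot\nabla\psi)\beta-2(\beta\cdot\nabla\psi)A\nabla\psi$ over $B_s$ gives
\begin{equation}\label{rellich}
D'(s)=\frac2{s^{N}}\int_{\partial B_s}\varpi(\beta\cdot\nabla\psi)^2-\frac2{s^{N-1}}\int_{B_s}\gamma\,\Delta_g\psi\ \beta\cdot\nabla\psi+O(D(s)).
\end{equation}

In the next statement, $\psi$ stands for $u$ minus a constant, divided by a large number $1/\tau$, and $f$ stands for the rescaled density. We write $f(Y)=\int_Yf$.

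\begin{proposition}\label{key}
For every $\eta\in(0,1)$ there is $\e=\e(N,\eta)\in(0,1)$ with the following property. Let $g$ satisfy \eqref{metric}. Let $\psi\in C^2(B_8)$ and $0<f\in C^1(B_8)$ solve
\begin{equation}\label{resc}
-\Delta_g\psi+b_1\psi=f-b_0,\qquad \tau\nabla f=f\nabla\psi,
\end{equation}
with constants $b_0\in\rr$, $b_1\in[0,1]$ and $\tau>0$. Assume that
\begin{equation}\label{small}
\|\psi\|_{L^1(B_8)}+|b_0|+\tau+E\le\e,\qquad\text{where }E:=\int_{B_8}f(1+\psi^+).
\end{equation}
Then
$$f\big(\{x\in B_1:\ \psi(x)\ge1,\ \tau\ln f(x)\le\e\}\big)\le\eta E .$$
\end{proposition}

Until the end of Section \ref{sec3} we assume \eqref{resc} and \eqref{small}. We define
$$\phi(x)=\int_{B_4}\frac{f(y)\,dy}{|x-y|^{N-2}},\qquad \phi_s(x)=\int_{B_s(x)}\frac{f(y)\,dy}{|x-y|^{N-2}},\qquad d\omega=f(1+\phi)\,dx,$$
$$\theta(x,s)=s^{2-N}f(B_s(x)),\qquad D(x,s)=s^{2-N}\int_{B_s(x)}|\nabla\psi|^2 .$$
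The first lemma shows that the force on the cells is a sum of central forces, up to an error controlled by $\omega$.

\begin{lemma}\label{repr}
\begin{itemize}
\item[(i)] We have $\omega(B_4)\le CE$, $\int_{B_3}|\nabla\psi|^2\le C\e$, and $|\psi|\le C(\phi+\e)$ in $B_3$.
\item[(ii)] There is a symmetric kernel with $c\le|x-y|^NK(x,y)\le C$ such that
\begin{equation}\label{force}
\Big|g^{-1}\nabla\psi(x)+\int_{B_4}K(x,y)(x-y)f(y)\,dy\Big|\le C(1+\phi(x))\qquad\text{for }x\in B_2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Proof of (i).} Let $G_0$ be the Dirichlet Green function of $-\Delta_g+b_1$ in $B_8$. For $x\in B_4$ we have $G_0\le C|x-y|^{2-N}$ and $|\nabla_xG_0|\le C|x-y|^{1-N}$, and also $G_0\ge c|x-y|^{2-N}$ if $y\in B_4$ (see \cite{gw}). By \eqref{small} and interior estimates, $\psi-G_0f=O(\e)$ in $C^1(B_4)$. Hence $\phi\le C(1+\psi^+)$ in $B_4$, which bounds $\omega(B_4)$.

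Next, $\psi-G_0(f1_{B_4})=O(\e)$ in $C^1(B_3)$, and the Dirichlet energy of $G_0(f1_{B_4})$ is at most $C\omega(B_4)$. This gives the other two claims, and also
\begin{equation}\label{grad}
|\psi(y)|+|\nabla\psi(y)|\le C+C\int_{B_4}|y-z|^{1-N}f(z)\,dz\qquad\text{in }B_3.
\end{equation}

\emph{Proof of (ii).} Fix $x\in B_2$ and freeze the coefficients:
$$-\Div(A(x)\nabla\psi)=\gamma(f-b_0-b_1\psi)+\Div\big((A-A(x))\nabla\psi\big).$$
The fundamental solution $\Phi$ of the left-hand side satisfies $g(x)^{-1}\nabla\Phi(z)=-z/(|S^{N-1}|\,|z|_x^N)$, where $|z|_x^2=g(x)z\cdot z$. Represent $\zeta\psi$ by means of $\Phi$, where $\zeta\in C_c^\infty(B_3)$ equals $1$ on $B_{5/2}$. Since $|A(y)-A(x)|\le C|x-y|$, we obtain
$$g^{-1}\nabla\psi(x)=-\int_{B_4}k(x,y)(x-y)f(y)\,dy+O\Big(1+\int_{B_3}\frac{|\psi|+|\nabla\psi|}{|x-y|^{N-1}}\,dy\Big),$$
with $k(x,y)=\gamma(y)/(|S^{N-1}|\,|x-y|_x^N)$. The error is $O(1+\phi(x))$, by \eqref{grad} and the bound $\int|x-y|^{1-N}|y-z|^{1-N}dy\le C|x-z|^{2-N}$. Finally $|k(x,y)-k(y,x)|\le C|x-y|^{1-N}$, so we may replace $k$ by its symmetric part $K$.
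\end{proof}

The second lemma collects the consequences of \eqref{rellich}.

\begin{lemma}\label{mono}
Let $x\in B_1$, $\rho\le1/8$, $\Lambda\ge\max\{1,\phi(x)\}$ and $\kappa\ge D(x,8\rho)+\tau\Lambda+\rho^2\Lambda^2$. Then for $0<s\le\rho$ and $0<\delta\le1/2$:
\begin{itemize}
\item[(i)] $\phi_\rho(x)-\phi_s(x)\le C\sqrt{\kappa\ln(2\rho/s)}$;
\item[(ii)] $\iint_{B_\rho(x)\times B_\rho(x)}|y-z|^{2-N}f(y)f(z)\,dy\,dz\le C\kappa\rho^{N-2}$;
\item[(iii)] $D(x,\delta s)\le C\delta^2\kappa+C\delta^{2-N}\big(s^{2-N}\omega(B_s(x))+s^2\kappa\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $q=b_0+b_1\psi$, so that $-\Delta_g\psi=f-q$. Since $\phi$ is superharmonic, Lemma \ref{repr} gives $\fint_{B_s(x)}|\psi|\le C\Lambda$. By Poincar\'e's inequality,
\begin{equation}\label{q}
\fint_{B_s(x)}q^2\le C(\Lambda^2+D(x,s))\qquad\text{for }s\le1 .
\end{equation}
We apply \eqref{rellich} after the affine change which moves $x$ to the origin and makes $g(x)=I$. It distorts radii by a factor less than $2$. By \eqref{resc},
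$$\int_{B_s}\gamma f\beta\cdot\nabla\psi=\tau\int_{B_s}\gamma\beta\cdot\nabla f\ge-C\tau f(B_s),$$
because the boundary term is positive. Hence, in the new coordinates,
$$D'\ge cs^{-N}\int_{\partial B_s}(\beta\cdot\nabla\psi)^2-CD-Cs\Lambda^2-C\tau\theta/s .$$
As $\int_0^{4\rho}\theta\,ds/s\le C\Lambda$, Gronwall's lemma bounds both $\sup_{s\le4\rho}D$ and $\int_{B_{4\rho}}|y|^{-N}(\beta\cdot\nabla\psi)^2$ by $C\kappa$. Integrating the equation over $B_s$ gives
$$\theta^2\le Cs^{1-N}\int_{\partial B_s}(\beta\cdot\nabla\psi)^2+Cs^4(\Lambda^2+\kappa).$$
Returning to the original coordinates, we have proved
\begin{equation}\label{square}
\sup_{s\le2\rho}D(x,s)+\int_0^{2\rho}\theta(x,s)^2\,\frac{ds}s\le C\kappa .
\end{equation}

\emph{Proof of (i).} We have $\phi_\rho-\phi_s\le C\int_s^{2\rho}\theta(x,t)\,dt/t$. Apply the Cauchy-Schwarz inequality and \eqref{square}.

\emph{Proof of (ii).} Let $J$ be the double integral and $V=|\cdot|^{2-N}*(f1_{B_\rho(x)})$, so that $\|\nabla V\|_{L^2}^2=CJ$. Test the equation with $\zeta V$, where $\zeta$ is a cut-off between $B_\rho(x)$ and $B_{2\rho}(x)$. Hardy's inequality, \eqref{q} and \eqref{square} give $J\le C(\kappa\rho^{N-2})^{1/2}J^{1/2}$.

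\emph{Proof of (iii).} In $B_s(x)$ write $\psi=\psi_1+\psi_2$, with $\Delta_g\psi_1=0$ and $\psi_2\in H^1_0$. By \eqref{square}, $|\nabla\psi_1|^2\le C\kappa/s^2$ in $B_{s/2}(x)$. Moreover $\int|\nabla\psi_2|^2\le C\omega(B_s(x))+Cs^2\int_{B_s(x)}q^2$. The claim follows from \eqref{q}.
\end{proof}

\section{The splitting estimate}\label{sec3}

We use the following case of \cite[Theorem 2.3]{se1}. If $\Theta$ is a smooth, compactly supported field of symmetric positive semidefinite matrices on $\rr^N$, then
\begin{equation}\label{serre}
\int_{\rr^N}(\det\Theta)^{\frac1{N-1}}\le C\,\|\Div\Theta\|_{L^1}^{\frac N{N-1}} .
\end{equation}
The determinant will be estimated from below by the next lemma.

\begin{lemma}\label{eigen}
Let $F\ge0$ be bounded and supported in a ball of radius $2h$, and let $m=\int F$. Let $q_1\le\dots\le q_N$ be the eigenvalues of
$$Q=\iint\frac{(x-y)\otimes(x-y)}{|x-y|^N}F(x)F(y)\,dx\,dy .$$
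Then $q_1\ge0$, $q_2\ge c\,h^{2-N}m^2$ and $q_3\ge c\tr Q$.
\end{lemma}

\begin{proof}
Clearly $Q\ge0$. Since $x_ix_j|x|^{-N}=-(N-2)^{-1}x_i\partial_j|x|^{2-N}$, the Fourier transform gives
$$Q=c'\int|\hat F(\xi)|^2\,\frac{|\xi|^2I-2\xi\otimes\xi}{|\xi|^4}\,d\xi,\qquad c'=c'(N)>0 .$$
In an orthonormal basis of eigenvectors,
$$q_1+q_2=2c'\int|\hat F|^2\,\frac{\xi_3^2+\dots+\xi_N^2}{|\xi|^4},\qquad q_1+q_2+q_3\ge c'\int\frac{|\hat F|^2}{|\xi|^2}=\frac{\tr Q}{N-2}.$$
It remains to note that $|\hat F(\xi)|\ge m/2$ for $|\xi|\le1/(4h)$.
\end{proof}

The following lemma limits the mass of a bundle of relative width $h$.

\begin{lemma}\label{split}
Let $x_0\in B_1$, $\rho\le1/8$, $\tau\le h\le1/100$ and $a,t>0$. Let $Y\subset B_{\rho/2}(x_0)$ be a Borel set on which $\phi_{h\rho}\ge a$ and $\theta(\cdot,h\rho)\ge t$. Then
$$\big(\rho^{2-N}f(Y)\big)^{N-1}\le\frac{C\,h}{a^{N-2}\,t^2}\,\big(\rho^{2-N}\omega(B_{2\rho}(x_0))\big)^N .$$
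\end{lemma}

\begin{proof}
Replace $f$ by $\rho^2f(x_0+\rho\,\cdot)$, and rescale $\psi$, $\phi$, $K$ and $g$ accordingly. We may then take $x_0=0$ and $\rho=1$. For $x\in B_1$ and $y\notin B_2$ we have $|x-y|^{1-N}\le|x-y|^{2-N}$. So \eqref{force} holds in $B_1$ with the integral restricted to $B_2$.

Define a positive semidefinite matrix-valued measure $T$ by
$$T=\frac12\iint_{B_2\times B_2}K(x,y)f(x)f(y)\,(x-y)\otimes(x-y)\int_0^1\delta_{y+s(x-y)}\,ds\ dx\,dy .$$
Its total mass is at most $C\omega(B_2)$. For $X\in C^1_c(B_1;\rr^N)$, the symmetry of $K$ and \eqref{force} give
\begin{align*}
\int\nabla X:dT&=\frac12\iint_{B_2\times B_2}Kf(x)f(y)\,(X(x)-X(y))\cdot(x-y)\\
&=-\int fX\cdot g^{-1}\nabla\psi+O\Big(\int|X|\,d\omega\Big).
\end{align*}
Since $f\nabla\psi=\tau\nabla f$, an integration by parts yields
\begin{equation}\label{divT}
\Big|\int\nabla X:dT\Big|\le C\int(\tau|\nabla X|+|X|)\,d\omega .
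\end{equation}

Let $\chi_h=h^{-N}\chi(\cdot/h)$ be a nonnegative mollifier supported in $B_{5h}$, with $\chi_h\ge ch^{-N}$ on $B_{3h}$. Let $0\le\zeta\in C_c^\infty(B_{4/5})$ equal $1$ on $B_{3/5}$. Set
$$\Theta=\zeta\,\chi_h*(T+hf1_{B_2}I).$$
By \eqref{divT} and $\tau\le h$, we have $\|\Div\Theta\|_{L^1}\le C\omega(B_2)$.

Cover $Y$ by balls $B_h(x_i)$, $x_i\in Y$, with bounded overlap, and put $n_i=f(Y\cap B_h(x_i))$. Let $Q_i$ and $m_i$ be given by Lemma \ref{eigen} for $F=f1_{B_{2h}(x_i)}$. The assumptions on $Y$ imply
$$m_i\ge n_i,\qquad m_i\ge th^{N-2},\qquad \tr Q_i\ge an_i .$$
On $B_h(x_i)$ we have $\Theta\ge ch^{-N}(Q_i+hm_iI)$. Therefore, by Lemma \ref{eigen},
$$\det\Theta\ge ch^{-N^2}\,(hn_i)\,(h^{N-2}t^2)\,(an_i)^{N-2}\qquad\text{on }B_h(x_i),$$
so that
$$\int_{B_h(x_i)}(\det\Theta)^{\frac1{N-1}}\ge c\,n_i\,\big(a^{N-2}t^2/h\big)^{\frac1{N-1}}.$$
Summing over $i$ and using \eqref{serre} proves the lemma.
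\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1. The scales.} By Lemma \ref{repr} we can choose $\Lambda=C/\eta\ge1$ so that $f(B_1\cap\{\phi>\Lambda\})\le\eta E/2$. It is enough to prove that $f(Y)\le\eta E/2$, where
$$Y=\{x\in B_1:\ \psi\ge1,\ \tau\ln f\le\e,\ \phi\le\Lambda\}.$$
For small $\e$, Lemma \ref{repr} gives $\phi\ge3a$ on $Y$, with $a=a(N)>0$.

We shall choose small constants in the order $\delta=\delta(N)$, then $\kappa_0\le\Lambda^{-2}$, then $\e\le\kappa_0^2$. Let $\kappa_j=2^{-j}\kappa_0$, and let $J\ge0$ be the last index with $\kappa_J\ge\tau/\kappa_0$. For $0\le j\le J$ put
$$h_j=\max\{\kappa_j^2,\tau\},\qquad \vartheta_j=h_j/\kappa_j,\qquad \rho_0=\kappa_0,\qquad \rho_{j+1}=\delta h_j\rho_j/8 .$$
Then $\tau\Lambda\le\kappa_j$ and $\rho_j^2\Lambda^2\le\kappa_j$. Also $\vartheta_j\le\kappa_0\max\{2^{-j},2^{j-J}\}$, whence
\begin{equation}\label{sum}
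\sum_{j\le J}\vartheta_j^{1/(2N)}\le C\kappa_0^{1/(2N)} .
\end{equation}
Define
$$Y_j=\{x\in Y:\ D(x,8\rho_i)\le\kappa_i\ \text{for }0\le i\le j\}.$$
For small $\e$ we have $Y_0=Y$, by Lemma \ref{repr}. At a point of $Y_j$, Lemma \ref{mono} applies with $\rho=\rho_i$ and $\kappa=3\kappa_i$ for each $i\le j$. Its part (i) gives
$$\phi-\phi_{\rho_{j+1}}\le\e\rho_0^{2-N}+C\sum_{i\le j}\sqrt{\kappa_i\ln(1/\kappa_i)}\le a .$$
Thus
\begin{equation}\label{remain}
\phi_{\rho_{j+1}}\ge2a\qquad\text{on }Y_j .
\end{equation}

\emph{Step 2. The mass lost at one step.} Let $j<J$, $s=h_j\rho_j$ and $t=\kappa_j\vartheta_j^{1/4}$. If $x\in Y_j\setminus Y_{j+1}$, then $D(x,\delta s)>\kappa_j/2$. For $\delta$ and then $\kappa_0$ small, Lemma \ref{mono} (iii) gives
$$s^{2-N}\omega(B_s(x))\ge c\kappa_j .$$
If in addition $\theta(x,s)<t$, then $f(B_s(x))\le C\vartheta_j^{1/4}\omega(B_s(x))$. By a covering with bounded overlap, these points have total $f$-mass at most $C\vartheta_j^{1/4}E$.

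Let $Y'$ be the rest of $Y_j\setminus Y_{j+1}$. For $x_0\in Y'$ put $m=\rho_j^{2-N}f(Y'\cap B_{\rho_j/2}(x_0))$. By \eqref{remain} and Lemma \ref{mono} (ii), $m\le C\kappa_j$. We multiply this by the inequality of Lemma \ref{split} and note that $\kappa_jh_j/t^2=\vartheta_j^{1/2}$. This gives
$$m^N\le C\vartheta_j^{1/2}\big(\rho_j^{2-N}\omega(B_{2\rho_j}(x_0))\big)^N .$$
Take $N$-th roots and sum over a maximal $\rho_j/2$-separated subset of $Y'$. We get $f(Y')\le C\vartheta_j^{1/(2N)}E$. By \eqref{sum},
\begin{equation}\label{lost}
f(Y\setminus Y_J)\le C\kappa_0^{1/(2N)}E .
\end{equation}

\emph{Step 3. The remaining set has exponentially small volume.} We have $\kappa_J<2\tau/\kappa_0$. Let $s=\rho_Je^{-c_1\kappa_0/\tau}$, with $c_1=c_1(N)$ small. By \eqref{remain} and Lemma \ref{mono} (i), $\phi_s\ge a$ on $Y_J$. Since $\int_{B_1}\phi_s\le Cs^2E$, we get $|Y_J|\le Cs^2E$. On $Y$ we have $f\le e^{\e/\tau}$. So, if $\e\le2c_1\kappa_0$,
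$$f(Y_J)\le C\rho_J^2E\le C\kappa_0^2E .$$
Together with \eqref{lost}, this gives $f(Y)\le\eta E/2$ for small $\kappa_0$.
\end{proof}

\section{The entropy inequality and the limit potential}\label{sec4}

We return to a sequence satisfying \eqref{hyp}. Let $G$ be the Neumann Green function of $-\Delta+1$ in $\Om$, which is comparable to $|x-y|^{2-N}$. We write
$$U_n=u_n/L_n,\qquad W=1-U,\qquad \Om_r(x)=\overline\Om\cap B_r(x).$$

\begin{lemma}\label{basic}
Along a subsequence \eqref{lim} holds with $U(x)=\int G(x,y)\,d\mu(y)$, and $0\le U\le1$ everywhere. For every $x\in\overline\Om$,
\begin{equation}\label{leb}
\fint_{\Om_r(x)}|W-W(x)|+r^{2-N}\mu(\Om_r(x))\to0\qquad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{p}, so that $u>0$. Put $z(t)=e^{-t}(e^{t\Delta}u)(x)$, with the Neumann heat semigroup. By Jensen's inequality, $z'=-e^{-t}(e^{t\Delta}v)(x)\le-e^{-t}e^{z-L}$. Hence
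$$e^{-t}e^{t\Delta}u\le L-\ln(1-e^{-t}).$$
Integrating over $\Om$ gives $M_n\le CL_n$, and \eqref{lim} follows by compactness. In the limit $e^{-t}e^{t\Delta}U\le1$, and the left-hand side increases to $\int G\,d\mu$ as $t\downarrow0$.

In particular $\int|x-y|^{2-N}d\mu(y)<\infty$ for every $x$, so the second term in \eqref{leb} tends to zero. The potential of $\mu|_{\Om_s(x)}$ has averages over the sets $\Om_r(x)$ bounded by $C\int_{\Om_s(x)}|x-y|^{2-N}d\mu$, which is small with $s$. The rest of $U$ is continuous at $x$. This proves \eqref{leb}.
\end{proof}

Theorem \ref{entropy} is trivial if $\cE=\infty$, so let $\cE<\infty$. Since $v\ln v\ge-1$, we may assume that $v_n\ln^+v_n/(M_nL_n)$ converges weakly to a measure $\sigma$ on $\overline\Om$ of total mass $\cE$.

\begin{lemma}\label{decay}
For every $\eta>0$ there are $\e_\eta,C_\eta>0$, depending only on $N$ and $\eta$, with the following property. If $x\in\overline\Om$, $r\le r_0$, $\alpha>0$ and
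\begin{equation}\label{flat}
\fint_{\Om_r(x)}|W-\alpha|+r^{2-N}\mu(\Om_r(x))+r^2\le\e_\eta\alpha,
\end{equation}
then $P(\Om_{r/32}(x))\le\eta P(\Om_r(x))+C_\eta\,\sigma(\Om_r(x))/\alpha$.
\end{lemma}

\begin{proof}
We may assume that $\sigma(\Om_r)\le\alpha P(\Om_r)$. Note that \eqref{flat} forces $\alpha\le2$. Use coordinates at $x$ of size $s=r/16$. If $r_0$ is small, the projection of $B_1$ to $\overline\Om$ contains $\Om_{r/32}$, and that of $\overline B_8$ is a compact subset of $\Om_r$. The projection is at most two-to-one. Set
$$\tau=\frac2{\alpha L_n},\qquad \psi=\tau\big(u_n-(1-\alpha)L_n\big)=2+\tau\ln v_n,\qquad f=\tau s^2v_n .$$
Then \eqref{resc} holds with $b_1=s^2$ and $b_0=2s^2(1-\alpha)/\alpha$. As $n\to\infty$, we have $\psi\to2(\alpha-W)/\alpha$ in $L^1$ and
$$E\le C\tau s^{2-N}M_n\big(P(\Om_r)+o(1)\big)\le C\e_\eta+o(1).$$
Let $\e$ be given by Proposition \ref{key} for a small multiple of $\eta$. If $\e_\eta$ is small, \eqref{small} holds for large $n$.

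We split the $v_n$-mass of $\Om_{r/32}$ into three parts. By Proposition \ref{key}, the part where $\psi\ge1$ and $\tau\ln f\le\e$ is at most $M_n(\eta P(\Om_r)+o(1))$. Where $\psi<1$ we have $v_n<e^{-1/\tau}$, so this part is $o(M_n)$. Where $\tau\ln f>\e$ we have $\ln v_n>\e\alpha L_n/2$, so this part is at most $2M_n(\sigma(\Om_r)+o(1))/(\e\alpha)$. Divide by $M_n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
For $P$-almost every $x$, the ratio $\sigma(\Om_r(x))/P(\Om_r(x))$ has a finite limit $\sigma'(x)$ as $r\to0$, and $\int\sigma'dP\le\cE$. For $P$-almost every $x$ we also have $\liminf_{r\to0}r^{-N}P(\Om_r(x))>0$. Hence there are arbitrarily small radii with
$$P(\Om_{r/32}(x))\ge2\eta P(\Om_r(x)),\qquad 2\eta:=32^{-N-1}.$$
If $W(x)>0$, then \eqref{leb} gives \eqref{flat} with $\alpha=W(x)$ for all small $r$. Lemma \ref{decay} then yields $\eta W(x)\le C_\eta\sigma'(x)$. Integrate with respect to $P$.
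\end{proof}

From here on constants may depend on $\Om$.

\begin{lemma}\label{clear}
Assume $\cE=0$.
\begin{itemize}
\item[(i)] We have $\ell>0$, and $U_n\to U$ strongly in $H^1(\Om)$.
\item[(ii)] There is $\e_0=\e_0(\Om)>0$ such that, if $\alpha>0$ and $\fint_{\Om_r(x)}|W-\alpha|+r^2\le\e_0\alpha$, then $\mu=0$ and $W\ge\alpha/2$ in $\Om_{r/4}(x)$.
\item[(iii)] The function $W$ is continuous, $\supp\mu=\{W=0\}$, and $\ell_0(\Om)\le\ell\le|\Om|$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Proof of (i).} By Theorem \ref{entropy}, $U=1$ $P$-almost everywhere. So $\mu\ne0$, that is $\ell>0$. Since $u_n=L_n+\ln v_n$,
$$\|U_n\|_{H^1}^2=\frac{M_n}{L_n}+\frac1{L_n^2}\int_\Om v_n\ln v_n\ \longrightarrow\ \ell=\int U\,d\mu=\|U\|^2_{H^1}.$$

\emph{Proof of (ii).} For small $\e_0$ the assumption forces $\alpha\le2$ and $r\le r_0$. Let $\mu'=\mu|_{\Om_{3r/4}(x)}$. Testing $\Delta(W-\alpha)=\mu-U$ with a cut-off function on the double shows that $\mu'$ has mass at most $C\e_0\alpha r^{N-2}$. Elliptic estimates then give
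\begin{equation}\label{harm}
|W+G\mu'-\alpha|\le C\e_0\alpha\qquad\text{in }\Om_{r/2}(x).
\end{equation}
Fix $y\in\Om_{r/4}(x)$ and let $s_k=32^{-k}r/4$. We claim that
$$\mu(\Om_{s_k}(y))\le32^{-(N+1)k}\mu(\Om_{s_0}(y))\qquad\text{for all }k\ge0.$$
Suppose this holds up to $k$. Then
$$\fint_{\Om_{s_k}(y)}G\mu'\le C\int(s_k+|y-z|)^{2-N}d\mu'(z)\le C\e_0\alpha .$$
By \eqref{harm}, condition \eqref{flat} holds on $\Om_{s_k}(y)$ with $\eta=32^{-N-1}$, if $\e_0$ is small. As $\sigma=0$ and $\mu=\ell P$, Lemma \ref{decay} gives the claim for $k+1$.

Thus $\mu(\Om_s(y))=o(s^N)$ at every $y\in\Om_{r/4}(x)$, so $\mu$ vanishes there. Also $G\mu'(y)\le C\e_0\alpha$, and \eqref{harm} gives $W(y)\ge\alpha/2$.

\emph{Proof of (iii).} If $W(x)>0$, then (ii) and \eqref{leb} show that $x\notin\supp\mu$, so $W$ is continuous near $x$. At its zeros $W$ is continuous because it is nonnegative and upper semicontinuous. Outside $\supp\mu$ we have $-\Delta_gW+W=1$, so $W>0$ there by the strong maximum principle.

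Finally $\ell=\int_\Om U\le|\Om|$. If $\ell$ were smaller than a constant $\ell_0(\Om)$, then (ii) would apply at every point with $\alpha=1$ and a fixed small $r$. This would give $\mu=0$, contrary to (i).
\end{proof}

\section{The free boundary}\label{sec5}

In this section $\cE=0$. We need a class of functions which contains $W$ and its blow-ups. Let $g$ be Euclidean or satisfy \eqref{metric}, and let $b_0,b_1\in[0,1]$. A \emph{configuration} is a continuous function $Z\ge0$ in $H^1_{\rm loc}$ of an open set, with $b_1Z\le b_0$, such that:
\begin{itemize}
\item[(a)] $\Delta_gZ+b_0-b_1Z$ is a nonnegative measure carried by $\{Z=0\}$;
\item[(b)] for every compactly supported Lipschitz vector field $X$,
$$\int2A^{ij}\partial_iZ\,\partial_jX^k\,\partial_kZ-\Div(A^{ij}X)\,\partial_iZ\,\partial_jZ=2\int\gamma(b_0-b_1Z)\,X\cdot\nabla Z;$$
\item[(c)] $Z(x)\ge\alpha/2$ whenever $\fint_{B_s(x)}|Z-\alpha|+b_0s^2<\e_1\alpha$.
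\end{itemize}
Here $\e_1=\e_1(\Om)>0$ is small and fixed.

The function $W$ is a configuration in $\Om$, with $b_0=b_1=1$. It is also one in coordinates of size $r\le r_0$ at any point of $\overline\Om$, with $b_0=b_1=r^2$. Indeed, (a) and (c) come from Lemma \ref{clear}. To get (b), multiply the equation of $1-U_n$ by $X\cdot\nabla(1-U_n)$ and use the strong convergence. The term containing $v_n$ is a constant times $L_n^{-2}\int v_n\Div(\gamma X)$, which tends to zero.

The rescaling $Z(x+s\,\cdot)/\alpha$ replaces $b_0$ and $b_1$ by $b_0s^2/\alpha$ and $b_1s^2$. The affine change which makes $g(x)=I$ alters $\e_1$ and the bound in \eqref{metric} only by bounded factors.

\begin{lemma}\label{compact}
A sequence of configurations which is bounded in $L^1_{\rm loc}$ has a subsequence converging to a configuration, locally uniformly and strongly in $H^1_{\rm loc}$.
\end{lemma}

\begin{proof}
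Since $Z_j\ge0$ and $\Delta_{g_j}Z_j\ge-1$, the sequence is locally bounded in $L^\infty\cap H^1$. Pass to a subsequence along which the data converge and $Z_j\rightharpoonup Z$. Take the upper semicontinuous representative of $Z$. As in Lemma \ref{basic}, every point is a Lebesgue point.

If $Z(x)>0$, then (c) gives $Z_j\ge Z(x)/2$ in a fixed neighborhood of $x$, for large $j$. There $Z_j$ solves a linear equation and converges in $C^1$. If $Z(x)=0$, the local maximum principle shows that $Z_j$ is as small as we wish near $x$, for large $j$. So the convergence is locally uniform, and (a) and (c) pass to the limit. Testing (a) with $\zeta Z_j$ and with $\zeta Z$, for a cut-off $\zeta$, shows that the local energies converge. Then (b) passes to the limit too.
\end{proof}

Let $Z(0)=0$ and $g(0)=I$. With $D(s)$ as in \eqref{rellich}, set
$$H(s)=s^{1-N}\int_{\partial B_s}\varpi Z^2,\qquad I(s)=s^{1-N}\int_{\partial B_s}\varpi Z\,\beta\cdot\nabla Z,\qquad \cN=\frac DH .$$
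Since $\Div(Ay/|y|)=(N-1)/|y|+O(1)$, we have $sH'=2I+O(sH)$. By (a) and Poincar\'e's inequality,
$$0\le D-I=s^{2-N}\int_{B_s}\gamma Z(b_0-b_1Z)\le Cb_0s^2\sqrt{H+D}.$$
By (b), identity \eqref{rellich} holds for almost every $s$, with $-\Delta_gZ$ replaced by $b_0-b_1Z$. The Cauchy-Schwarz inequality then gives $sD'\ge2I^2/H-CsD-Cb_0s^2\sqrt D$. Therefore, where $H>0$,
\begin{equation}\label{freq}
s\cN'\ge-C(1+\cN)^{3/2}\xi,\qquad \Big|\frac{sH'}H-2\cN\Big|\le C(1+\cN)^{1/2}\xi,\qquad \xi:=s+\frac{b_0s^2}{\sqrt H}.
\end{equation}

We call $Z$ \emph{harmonic} if $g$ is Euclidean and $b_0=0$. In that case there are no error terms, and we have Almgren's usual conclusions: unless $Z\equiv0$, $H$ is positive, $\cN$ is nondecreasing, and $\cN$ is constant only if $Z$ is homogeneous. A \emph{cone} is a nonzero Euclidean configuration in $\rr^N$, with $b_1=0$, which is homogeneous of positive degree. The proof of the next lemma follows an idea of \cite{nttv}.

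\begin{lemma}\label{cone}
A harmonic cone has degree at least $1$. If its degree is $1$, it is a multiple of $|y\cdot e|$ for a unit vector $e$.
\end{lemma}

\begin{proof}
By Lemma \ref{compact}, the infimum $d$ of the degrees is attained. Let $Z$ have degree $d$ and let $Z(z)=0$. The blow-ups at $z$ are harmonic cones, so the frequency centered at $z$ satisfies $\cN(0+)\ge d=\cN(\infty)$. Thus $Z$ is also homogeneous about $z$, and hence invariant in the direction $z$.

It follows that $\{Z=0\}$ is a linear subspace along which $Z$ is invariant. If its codimension were at least two, it would be removable, contradicting the minimum principle. So it is a hyperplane, and $Z$ is linear on each side. By (b) the two slopes have the same modulus.
\end{proof}

We call a zero of $Z$ \emph{regular} if near it $Z=|\tilde Z|$, where $\tilde Z\in W^{2,p}$ for all $p<\infty$ and $\nabla\tilde Z\ne0$. The other zeros are \emph{singular}.

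\begin{lemma}\label{reg}
There are $\delta,s_0\in(0,1/10)$ with the following property. Let $Z$ be a configuration in $B_1$ with $Z(0)=0$. Suppose that for some $s_1\le s_0$
\begin{equation}\label{crit}
H(s_1)>s_1^3\qquad\text{and}\qquad\cN(s_1)<1+\delta .
\end{equation}
Then $0$ is a regular zero, and $\cN(s_1)\ge1-C\sqrt{s_1}$.
\end{lemma}

\begin{proof}
\emph{Step 1. The frequency stays close to one.} As long as $H>s^3$ and $\cN\le2$, we have $\xi\le2\sqrt s$, and $\cN+C\sqrt s$ is nondecreasing by \eqref{freq}. So, as $s$ decreases from $s_1$, we keep $\cN<1+2\delta$ and $sH'/H<3$, and hence also $H>s^3$. Thus $\cN(0+)$ exists. By Lemma \ref{compact}, the functions $Z(s\,\cdot)/\sqrt{H(s)}$ subconverge to harmonic cones of that degree. By Lemma \ref{cone}, $\cN(s)\ge1-C\sqrt s$ for $s\le s_1$.

Condition \eqref{crit} also holds at all zeros near the origin. Taking $s_0$ small in terms of $\delta$, we get $|\cN-1|\le2\delta$ at these zeros and at all scales below $s_1$.

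\emph{Step 2. The zero set has two sides.} Fix a small $\delta'>0$. If $\delta$ and $s_0$ are small, Lemmas \ref{compact} and \ref{cone} imply the following. For every zero $p$ near the origin and every small dyadic $t$, there is a unit vector $e=e(p,t)$ such that a multiple of $Z(p+t\,\cdot)$ is $\delta'$-close to $|y\cdot e|$ in $B_{20}$. Moreover its zero set is $\delta'$-close to $e^\perp$ there, in the Hausdorff distance. For the last assertion, note that a limit of configurations without zeros in a ball is $C^1$ in that ball.

If $|p-q|\le10t$ and $t'\in\{t,t/2\}$, then $e(q,t')$ is $C\delta'$-close to $\pm e(p,t)$. Orient these vectors consistently at one initial scale, and then from $t$ to $t/2$ for each $p$. By induction on the scale, the sign is always $+$.

Let $x$ be near the origin with $Z(x)>0$. Take a nearest zero $p$ and the dyadic $t$ with $t\le|x-p|<2t$. Then $|(x-p)\cdot e(p,t)|\ge t/2$. The sign of $(x-p)\cdot e(p,t)$ does not depend on the choice of $p$ and is locally constant in $x$. It splits $Z$ as $Z_++Z_-$, and both parts are nontrivial in every blow-up at a zero near the origin.

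\emph{Step 3. Reflection.} The distributions $\mu_\pm=\Delta_gZ_\pm+(b_0-b_1Z)1_{\{Z_\pm>0\}}$ are nonnegative measures on $\{Z=0\}$, as one sees from $(Z_\pm-\e)^+$ by letting $\e\to0$. Let $p$ be a Lebesgue point of $d\mu_+/d(\mu_++\mu_-)$, with value $k$, and let $Z^\infty$ be a blow-up at $p$.

Then $(1-k)Z^\infty_+-kZ^\infty_-$ is a nonzero harmonic function on $\rr^N$, homogeneous of degree less than $2$. So it is linear, and Lemma \ref{cone} forces $k=1/2$. Hence $\mu_+=\mu_-$, and $\tilde Z=Z_+-Z_-$ has bounded Laplacian. Thus $\tilde Z\in W^{2,p}$ for all $p<\infty$. Finally $\nabla\tilde Z(0)\ne0$, because $H(s)>s^3$ for small $s$.
\end{proof}

At the other zeros the source $b_0$ need not be negligible. We treat them with functionals of Weiss type, in the spirit of \cite{sw,st}.

\begin{lemma}\label{blow}
Let $Z\not\equiv0$ be a Euclidean configuration in a connected open set, with $Z(0)=0$, and let $s_j\to0$. Along a subsequence, suitable multiples of $Z(s_j\,\cdot)$ converge to a cone.
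\end{lemma}

\begin{proof}
For $k\ge2$ put
$$\cW_k(s)=s^{-2k}\Big(D-kH-s^{2-N}\int_{B_s}(2b_0Z-b_1Z^2)\Big).$$
The identities for $D'$, $H'$ and $D-I$ are now exact. They give
$$\cW_k'=\frac2{s^{N+2k}}\int_{\partial B_s}(y\cdot\nabla Z-kZ)^2+\frac1{s^{N+2k-1}}\int_{B_s}\big((2k-4)b_0Z+2b_1Z^2\big)\ge0 .$$
If $Z$ vanished to infinite order at some point, then there $\cW_k\ge0$, and so $kH\le D$, for every $k$. Then $Z$ would vanish in the largest ball about that point, and by connectedness everywhere. So this does not happen. If $b_0=0$, the lemma follows from the monotonicity of $\cN$. Let $b_0>0$.

\emph{Step 1. Nondegeneracy.} Put $h(s)=H(s)/s^4$ and $m(s)=s^{-2}\sup_{B_s}Z$. Then
$$sh'=2\cW_2+2b_0s^{-N-2}\int_{B_s}Z .$$
Suppose that $\cW_2(0+)\ge0$. Then $h$ is nondecreasing, and $Z\ge Z^2/\sup Z$ gives $sh'(s)\ge c\,h(s/2)/m(s)$. Since $h$ is bounded near $0$, so is $m$, and this forces $h(0+)=0$. By Lemma \ref{compact}, $m(s)\to0$. Integrating over $(s,2s)$ gives $h(s/2)=o(h(2s))$. So $Z$ vanishes to infinite order, in the $L^2$ sense, which is impossible.

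Hence $\cW_2(0+)<0$, and $H(s)+s^2\fint_{B_s}Z\ge cs^4$ for small $s$. Integrating in $s$,
$$\alpha_j:=\Big(\fint_{B_{s_j}}Z^2\Big)^{1/2}\ge cs_j^2 .$$

\emph{Step 2. Homogeneity.} From $\cW_2\le C$ we get $sH'\le2D\le C(H+s^4)$. So the functions $Z(s_j\,\cdot)/\alpha_j$ are locally bounded in $L^2$. After division by a fixed constant, they subconverge to a nonzero configuration $Z^\infty$ in $\rr^N$.

If $\alpha_j/s_j^2$ stays bounded, then $\cW_2(0+)$ is finite. The functional $\cW_2$ of $Z^\infty$ is then constant, so $Z^\infty$ is homogeneous of degree $2$.

If $\alpha_j/s_j^2\to\infty$, then $Z^\infty$ is harmonic and its frequency is at most $2$. If the frequency is identically $2$, we are done. Otherwise there are $t,\delta'>0$ with $\cN(ts_j)\le2-2\delta'$ and $h(ts_j)\to\infty$. For one large $j$, \eqref{freq} and a continuity argument give
$$\cN(s)\le2-\delta',\qquad h(s)\ge h(ts_j)\,(ts_j/s)^{\delta'}\qquad\text{for all }s\le ts_j .$$
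Thus $\xi/s$ is integrable at $0$, and $\cN(0+)$ exists. So $Z^\infty$ has constant frequency and is homogeneous.
\end{proof}

Let $\cR$ and $\cS$ be the sets of regular and singular zeros of $W$ in $\overline\Om$, regularity being understood on the double. Clearly $\cS$ is closed.

\begin{proposition}\label{fb}
\begin{itemize}
\item[(i)] $W$ is Lipschitz, with a constant depending only on $\Om$.
\item[(ii)] If $x\in\cS$, then $\sup_{\Om_s(x)}W\le Cs^{1+\delta}$ and $\mu(\Om_s(x))\le Cs^{N-1+\delta}$.
\item[(iii)] If $W\not\equiv0$, then $\dim(\cS\cap\Om)\le N-2$ and $\mu(\cS)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Proof of (i).} Use coordinates of size $r_0$ at a zero of $W$. Whenever $s\le s_0$ and $H>s^3$, Lemma \ref{reg} gives $\cN\ge1-C\sqrt s$. By \eqref{freq}, $sH'/H\ge2-C\sqrt s$ there. So if $H(s_1)\ge Ks_1^2$ with $K$ large, then $H(s)\ge cKs^2$ on $[s_1,s_0]$. Since $W\le1$, this bounds $K$. Thus $H\le Cs^2$, and the local maximum principle gives $W\le C\operatorname{dist}(\cdot,\Gamma)$. Gradient estimates in $\{W>0\}$ finish the proof.

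\emph{Proof of (ii).} At a singular zero, $\cN\ge1+\delta$ whenever $s\le s_0$ and $H>s^3$. The same argument gives $H\le Cs^{2+2\delta}$, and hence the bound on $W$. The bound on $\mu=\Delta W+U$ follows by testing with a cut-off function.

\emph{Proof of (iii).} A regular zero satisfies \eqref{crit} for small $s_1$, and \eqref{crit} is stable under the convergence of Lemma \ref{compact}. So limits of singular zeros are singular. Together with Lemma \ref{blow}, this allows Federer's dimension reduction \cite[Appendix A]{si}. If $\dim(\cS\cap\Om)>N-2$, it produces a cone which depends on one variable and is singular at the origin.

Such a cone has the form $k_\pm|y_1|^d$ on $\{\pm y_1>0\}$. The equation $-Z''=b_0\ge0$ in $\{Z>0\}$ forces $d=1$ and $b_0=0$. By Lemma \ref{cone} the origin is regular, a contradiction. Finally $\cS\subset(\cS\cap\Om)\cup\partial\Om$ has dimension at most $N-1$, so (ii) gives $\mu(\cS)=0$.
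\end{proof}

\section{A Morse index estimate and the proof of the main theorem}\label{sec6}

The last ingredient combines the stability estimate used by Farina \cite{f} with a stopping time.

\begin{lemma}\label{index}
If $N\ge3$, every solution of \eqref{p} satisfies $\int_\Om v^{5/4}\le C(1+\ind(u))$, with $C=C(\Om)$.
\end{lemma}

\begin{proof}
Consider the dyadic cubes $Q$ of side $r\le1$ which meet $\Om$. Call $Q$ stable if $\int v\varphi^2\le\int|\nabla\varphi|^2+\varphi^2$ for all $\varphi\in H^1(\Om)$ vanishing outside $2Q$.

Let $Q$ be stable, $\zeta\in C_c^1(2Q)$ and $z=v^{1/8}$. Test \eqref{p} with $z^2\zeta^2$, and use $u>0$ and then stability:
$$16\int\zeta^2|\nabla z|^2+16\int z\zeta\nabla z\cdot\nabla\zeta\le\int vz^2\zeta^2\le\int|\nabla(z\zeta)|^2+z^2\zeta^2 .$$
Hence $\int v^{5/4}\zeta^2\le C\int v^{1/4}(|\nabla\zeta|^2+\zeta^2)$. Taking for $\zeta$ the fifth power of a cut-off function and using H\"older's inequality, we get
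$$\int_{Q\cap\Om}v^{5/4}\le Cr^{N-5/2}.$$

All sufficiently small cubes are stable, so the maximal stable cubes cover $\Om$. Each generation contains at most $C\ind(u)$ unstable cubes, because unstable cubes with disjoint doubles give orthogonal negative directions. So for $k\ge1$ there are at most $C\ind(u)$ maximal stable cubes of side $2^{-k}$. Since $N>5/2$, we can sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cE>0$. By Jensen's inequality and Lemma \ref{index},
$$\frac1{4M_n}\int_\Om v_n\ln v_n\le\ln\Big(\frac1{M_n}\int_\Om v_n^{5/4}\Big)\le C+\ln(1+\ind(u_n)).$$
The left-hand side is also at most $\frac14\ln\max v_n$. This gives both lower bounds in (A), for any $\kappa<\cE/4$. If $U_n\to U$ strongly in $H^1$, then
$$\frac1{L_n^2}\int_\Om v_n\ln^+v_n=\langle U_n,(U_n-1)^+\rangle_{H^1}\to0,$$
because $U\le1$. Since $\cE>0$, this forces $\ell=0$, that is $U\equiv0$. So (A) is proved.

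Let $\cE=0$. Lemma \ref{clear} gives the bounds on $\ell$, the strong convergence and $\supp\mu=\Gamma$. Proposition \ref{fb} gives the Lipschitz bound and, if $U\not\equiv1$, the claims on $\cS$.

Near a point of $\cR$ we have $1-U=|\tilde W|$ on the double, with $\tilde W\in W^{2,p}$ for all $p<\infty$ and $\nabla\tilde W\ne0$. This proves (i). At a point of $\cR\cap\partial\Om$ the function $|\tilde W|$ is even, so $\tilde W$ is either odd or even. In the first case $\Gamma$ coincides locally with $\partial\Om$. In the second, $\partial_\nu\tilde W=0$ and $\Gamma$ meets $\partial\Om$ orthogonally. This proves (ii).

Finally, the part of $\Delta_g|\tilde W|$ carried by $\{\tilde W=0\}$ is $2|\nabla\tilde W|\,\mathcal H^{N-1}$. On the double, the mass which $\mu$ gives to $\partial\Om$ is counted twice. Since $\mu(\cS)=0$, we obtain \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bordo}]
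Since $\mu(\Om)=0$, we have $\emptyset\ne\Gamma\subset\partial\Om$. So $W$ is positive and superharmonic in $\Om$, and Hopf's lemma gives $W\ge c\operatorname{dist}(\cdot,\partial\Om)$. By Proposition \ref{fb} (ii), $\cS$ is empty. By Theorem \ref{main} (ii), $\Gamma$ is then open in $\partial\Om$, and it is also closed. If $\partial\Om$ is connected, then $\Gamma=\partial\Om$ and $U=\mathcal U$, and \eqref{mu} identifies $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ap} O. Agudelo, A. Pistoia, \emph{Boundary concentration phenomena for the higher-dimensional Keller-Segel system}, Calc. Var. Partial Differential Equations 55 (2016), Art. 132.

\bibitem{bbo} F. Bethuel, H. Brezis, G. Orlandi, \emph{Asymptotics for the Ginzburg-Landau equation in arbitrary dimensions}, J. Funct. Anal. 186 (2001), 432--520.

\bibitem{b} P. Biler, \emph{Local and global solvability of some parabolic systems modelling chemotaxis}, Adv. Math. Sci. Appl. 8 (1998), 715--743.

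\bibitem{bcn1} D. Bonheure, J.-B. Casteras, B. Noris, \emph{Layered solutions with unbounded mass for the Keller-Segel equation}, J. Fixed Point Theory Appl. 19 (2017), 529--558.

\bibitem{bcn2} D. Bonheure, J.-B. Casteras, B. Noris, \emph{Multiple positive solutions of the stationary Keller-Segel system}, Calc. Var. Partial Differential Equations 56 (2017), Art. 74.

\bibitem{dpv} M. del Pino, A. Pistoia, G. Vaira, \emph{Large mass boundary condensation patterns in the stationary Keller-Segel system}, J. Differential Equations 261 (2016), 3414--3462.

\bibitem{dw} M. del Pino, J. Wei, \emph{Collapsing steady states of the Keller-Segel system}, Nonlinearity 19 (2006), 661--684.

\bibitem{f} A. Farina, \emph{Stable solutions of $-\Delta u=e^u$ on $\rr^N$}, C. R. Math. Acad. Sci. Paris 345 (2007), 63--66.

\bibitem{fwww} H. Fu, K. Wang, W. Wang, K. Wu, \emph{Small-energy regularity for stationary weak solutions of the Liouville equation}, arXiv:2609.26026.

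\bibitem{gl} N. Garofalo, F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.

\bibitem{gw} M. Gr\"uter, K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982), 303--342.

\bibitem{ik} J. H. Irving, J. G. Kirkwood, \emph{The statistical mechanical theory of transport processes. IV}, J. Chem. Phys. 18 (1950), 817--829.

\bibitem{ks} E. F. Keller, L. A. Segel, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theoret. Biol. 26 (1970), 399--415.

\bibitem{kprv} M. Kowalczyk, A. Pistoia, P. Rybka, G. Vaira, \emph{Free boundary problems arising in the theory of maximal solutions of equations with exponential nonlinearities}, arXiv:1808.00125.

\bibitem{nttv} B. Noris, H. Tavares, S. Terracini, G. Verzini, \emph{Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition}, Comm. Pure Appl. Math. 63 (2010), 267--302.

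\bibitem{pv} A. Pistoia, G. Vaira, \emph{Steady states with unbounded mass of the Keller-Segel system}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 203--222; arXiv:1211.1900.

\bibitem{s} R. Schaaf, \emph{Stationary solutions of chemotaxis systems}, Trans. Amer. Math. Soc. 292 (1985), 531--556.

\bibitem{ss} T. Senba, T. Suzuki, \emph{Some structures of the solution set for a stationary system of chemotaxis}, Adv. Math. Sci. Appl. 10 (2000), 191--224.

\bibitem{se1} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{se2} D. Serre, \emph{Compensated integrability. Applications to the Vlasov-Poisson equation and other models of mathematical physics}, J. Math. Pures Appl. 127 (2019), 67--88.

\bibitem{si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, Canberra, 1983.

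\bibitem{st} N. Soave, S. Terracini, \emph{The nodal set of solutions to some elliptic problems: sublinear equations, and unstable two-phase membrane problem}, Adv. Math. 334 (2018), 243--299.

\bibitem{sw} N. Soave, T. Weth, \emph{The unique continuation property of sublinear equations}, SIAM J. Math. Anal. 50 (2018), 3919--3938.

\bibitem{tt} H. Tavares, S. Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations 45 (2012), 273--317.

\bibitem{ww} G. Wang, J. Wei, \emph{Steady state solutions of a reaction-diffusion system modeling chemotaxis}, Math. Nachr. 233/234 (2002), 221--236.

\bibitem{two} \emph{A regularity theory for stationary two-valued harmonic functions}, preprint, arXiv:2503.23318.

\bibitem{multi} \emph{Interior regularity for Dir-stationary multi-valued maps}, preprint, arXiv:2612.14962.

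\end{thebibliography}

\end{document}
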